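\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sig}{\boldsymbol{\Sigma}^1_1}
\newcommand{\conc}{{}^\smallfrown}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Complete positive scalar curvature is not a Borel property]{Complete positive scalar curvature is a non-Borel property of open manifolds}
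\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C21, 03E15; Secondary: 53C27, 57R65}
\keywords{positive scalar curvature, open manifold, complete analytic set}

\begin{document}

\begin{abstract}
We study the problem of characterizing the open manifolds that carry a complete metric of positive scalar curvature. In every dimension $n\geq4$ these manifolds form a complete analytic set, even among one-ended spin manifolds with a fixed fundamental group, and the same holds for nonnegative scalar curvature. Hence the higher-dimensional form of Yau's classification problem has no Borel solution.
\end{abstract}

\maketitle

An \emph{open manifold} is a connected, noncompact smooth manifold without boundary. A basic problem about scalar curvature is to determine which open manifolds carry a \emph{complete} Riemannian metric with $\scal>0$. In dimension two only the plane does. In dimension three this is Problem~27 on Yau's list~\cite{Yau}, and a classification is given in the recent preprint~\cite{Three}. In higher dimensions the problem has been studied since the work of Gromov and Lawson~\cite{GL83}, see the surveys~\cite{Gromov,RS94}, and no characterization is known.

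Descriptive set theory lets us ask whether a characterization can exist. An open manifold is specified by a sequence of compact pieces, so the open $n$-manifolds are parametrized by a Polish space. The property that interests us is defined by quantifying over all metrics, and there is no evident reason for it to be Borel. A structure theorem can remove such a quantifier. For instance, an orientable open $3$-manifold has a complete metric with $\scal\geq1$ exactly when it is a possibly infinite connected sum of spherical space forms and copies of $S^2\times S^1$~\cite{Gromov,Wang}. Equivalently, each compact subset lies in a punctured finite connected sum of this kind, and that is a Borel condition.

We prove that for every $n\geq 4$ the open $n$-manifolds with a complete metric of positive scalar curvature form a $\Sig$-complete set. So no Borel condition on the topology of the manifold describes them, and no coanalytic condition does either. In particular, a list of obstructions which are witnessed by countable data, with a Borel test for the witness, can never be complete. The same is true for nonnegative scalar curvature.

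Three lines of earlier work are relevant.

\begin{enumerate}[wide, labelwidth=!, labelindent=0pt]
\item \emph{Obstructions to $\scal>0$.} Gromov and Lawson used their relative index theorem to exclude complete metrics with $\scal>0$ on $\Lambda^2$-enlargeable manifolds~\cite{GL83}. Cecchini excluded them on $N\times\R$ when $N$ is a closed spin manifold with nonzero Rosenberg index~\cite{Cecchini}. Chodosh and Li excluded them on the connected sum of a torus with an arbitrary manifold, in dimensions at most seven~\cite{CL}.

\item \emph{Obstructions to $\scal\geq1$.} The closest earlier work is that of Chang, Weinberger and Yu~\cite{CWY} and of Weinberger, Xie and Yu~\cite{WXY}. They built manifolds by surgery on which $\scal\geq1$ is prevented by a $\varprojlim^1$ index that no compact piece detects. The use of an inverse sequence at infinity to hide an obstruction comes from these papers. Their index requires a uniform lower bound on the scalar curvature, whereas we must allow arbitrarily fast decay.

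\item \emph{Descriptive complexity.} Hjorth and Kechris~\cite{HK} and Bergfalk and Smythe~\cite{BS} determined the complexity of several isomorphism relations between manifolds. In algebra, Solecki~\cite{Solecki} and Downey and Montalb\'an~\cite{DM} encoded trees in abelian groups by divisibility conditions. We use a simple encoding of this type.
\end{enumerate}

Section~\ref{sec:analytic} sets up the space of manifolds and gives the easy upper bound. In Section~\ref{sec:trees} we assign to each tree a complex containing a circle, which can be pushed off to infinity if the tree has an infinite branch. The next two sections contain the geometric tools. The first is an obstruction: on a complete spin $n$-manifold with $\scal>0$, the pairing of $H^2_c(M;\Z)$ with a product of $n-2$ rational classes of degree one factors through a free abelian group. The second is a bordism theorem for open manifolds which is valid from dimension four on. In Section~\ref{sec:main} we attach copies of the complex to an infinite graph manifold and prove the main result, Theorem~\ref{th:main}.

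\section{Positive scalar curvature is an analytic property}\label{sec:analytic}

A subset of a Polish space is \emph{analytic}, or $\Sig$, if it is the projection of a Borel subset of a product with another Polish space. An analytic set is \emph{$\Sig$-complete} if every analytic subset of $\N^\N$ is its preimage under a continuous map. The complement of a $\Sig$-complete set is not analytic, so such a set is not Borel; see~\cite{Kechris}.

Fix $n\geq2$. Up to diffeomorphism there are countably many closed $(n-1)$-manifolds, including the empty one, and we fix a representative of each. Between any two of these there are countably many compact cobordisms up to diffeomorphism relative to the boundary, and we fix collared representatives. A \emph{code} is a sequence $(L_0,L_1,\ldots)$ of such cobordisms in which $L_0$ has empty incoming boundary, the outgoing boundary of $L_i$ is the incoming boundary of $L_{i+1}$, and each union $L_0\cup\cdots\cup L_i$ is connected with nonempty boundary. The set $\cM_n$ of codes is closed in a countable power of a countable discrete set, so it is a Polish space.

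Each code determines an open manifold $\bigcup_iL_i$, and every open $n$-manifold arises in this way. We do not distinguish between a code and its manifold. Let $\cP_n\subset\cM_n$ consist of the manifolds that have a complete metric with $\scal>0$, and define $\cP_n^{\geq}$ in the same way with $\scal\geq0$.

\begin{theorem}\label{th:analytic}
The sets $\cP_n$ and $\cP_n^{\geq}$ are analytic.
\end{theorem}

\begin{proof}
The pairs $(L,g)$, where $L$ is one of our cobordisms and $g$ is a metric on $L$, form a Polish space in the $C^\infty$ topology. Consider the sequences $(L_i,g_i)_{i\in\N}$ for which $(L_i)$ is a code. It is a closed condition that the $g_i$ fit together smoothly, and the conditions $\scal>0$ and $\scal\geq0$ are Borel. Completeness means that the distance from $L_0$ to the boundary of $L_0\cup\cdots\cup L_i$ tends to infinity with $i$. Each of these distances is a continuous function of the sequence, so completeness is also a Borel condition. Now project to $\cM_n$.
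\end{proof}

\section{Encoding trees in mapping telescopes}\label{sec:trees}

By a \emph{tree} we mean a nonempty set $T\subset\N^{<\N}$ of finite sequences that contains the initial segments of its members. The trees form a closed subset of $2^{\N^{<\N}}$. A tree is \emph{ill-founded} if it contains all finite initial segments of some $b\in\N^\N$, called a \emph{branch}, and \emph{well-founded} otherwise. The set of ill-founded trees is $\Sig$-complete~\cite[27.1]{Kechris}.

Let $S=(\{2,3\}\times\N)^{<\N}$, and for $s\in S$ let $\bar s\in\N^{<\N}$ be the sequence of second coordinates. Given a tree $T$, let $C_T$ be the abelian group with generators $x_s$ and $y_{s,p,m}$, where $s\in S$, $p\in\{2,3\}$ and $m\in\N$, and with relations
\begin{equation}\label{relations}
\begin{aligned}
x_s&=y_{s,2,0}+y_{s,3,0},\\
y_{s,p,m}&=p\,y_{s,p,m+1}+x_{s\conc(p,m)},\\
x_s&=0\qquad\text{if }\bar s\notin T.
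\end{aligned}
\end{equation}

\begin{example}
Let $T=\{\emptyset\}$ and read~\eqref{relations} as a system of equations in integers. It says that $x_\emptyset$ is the sum of a number divisible by all powers of $2$ and a number divisible by all powers of $3$. Any finitely many of the equations have a solution with $x_\emptyset=1$, but the whole system forces $x_\emptyset=0$.
\end{example}

\begin{lemma}\label{lem:group}
If $T$ is well-founded, then $\Hom(C_T,\Z)=0$. If $T$ is ill-founded, then some $\lambda\in\Hom(C_T,\Z)$ satisfies $\lambda(x_\emptyset)=1$.
\end{lemma}

\begin{proof}
Let $\lambda\in\Hom(C_T,\Z)$ and $s\in S$. Suppose that $\lambda(x_{s\conc(p,m)})=0$ for all $(p,m)$. Then each $\lambda(y_{s,p,m})$ is divisible by all powers of $p$, so it is zero, and therefore $\lambda(x_s)=0$. Consequently, if $\lambda\neq0$, then $\lambda(x_s)\neq0$ for some $s$, and every such $s$ has a one-step extension with the same property. By the last relation in~\eqref{relations} this produces a branch of $T$.

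Now let $b$ be a branch of $T$. Set $\lambda(x_s)=\lambda(y_{s,p,m})=0$ whenever $\bar s$ is not an initial segment of $b$. Define the other values by recursion, starting with $\lambda(x_\emptyset)=1$. Suppose that $\bar s$ is an initial segment of $b$, that the next term of $b$ is $l$, and that $\lambda(x_s)$ has been defined. Write $\lambda(x_s)=2^lz_2+3^lz_3$ with $z_2,z_3\in\Z$, and put
\[
\lambda(x_{s\conc(p,l)})=z_p,\qquad
\lambda(y_{s,p,m})=\begin{cases}p^{\,l-m}z_p&\text{if }m\leq l,\\0&\text{if }m>l.\end{cases}
\]
These values satisfy~\eqref{relations}.
\end{proof}

Enumerate the generators, beginning with $x_\emptyset$. Let $C_i$ be the abelian group on the first $i+1$ generators, subject to the relations~\eqref{relations} that involve only these. Then $C_0=\Z x_\emptyset$ and $C_T=\varinjlim C_i$. Each $C_i$ depends on whether finitely many sequences belong to $T$.

Choose a finite $2$-complex $B_i$ with one vertex and with $\pi_1B_i=\Hom(C_i,\Z)$. We take $B_0=S^1$, with vertex $1$, and we let its generator be the homomorphism $x_\emptyset\mapsto1$. Choose cellular maps $\varphi_i:B_{i+1}\to B_i$ that induce the restriction homomorphisms. Let $Y_T$ be the mapping telescope of
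\[
B_0\xleftarrow{\ \varphi_0\ }B_1\xleftarrow{\ \varphi_1\ }B_2\longleftarrow\cdots,
\]
with $B_i$ placed at height $i$. It is a locally finite complex, and its vertices lie along a ray $\rho\cong[0,\infty)$. The part $Y_T^{\geq i}$ at height at least $i$ deformation retracts to $B_i$, and the retraction sends the ray to the vertex.

\begin{lemma}\label{lem:push}
If $T$ is ill-founded, then there is a proper map $h:S^1\times[0,\infty)\to Y_T$ which maps $S^1\times\{0\}$ identically onto $B_0$ and $\{1\}\times[0,\infty)$ identically onto $\rho$.
\end{lemma}

\begin{proof}
Take $\lambda$ from Lemma~\ref{lem:group}. Its restriction to $C_i$ is represented by a based loop $\ell_i$ in $B_i$, and we may take $\ell_0$ to be the identity. Define $h$ by $\ell_i$ on $S^1\times\{i\}$, and as prescribed on the ray. Since $\varphi_i\circ\ell_{i+1}$ and $\ell_i$ are homotopic as based loops, $h$ extends to a map from $S^1\times[i,i+1]$ into the mapping cylinder of $\varphi_i$. The resulting map is proper.
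\end{proof}

\section{An obstruction to complete positive scalar curvature}\label{sec:obstruction}

We measure a $2$-form, or the curvature $R^F$ of a bundle, by the maximum of its norm on orthonormal pairs of vectors. We write $\TT^k=\R^k/\Z^k$. The only analytic input in this section is the following consequence of the Lichnerowicz formula and the relative index theorem~\cite[Theorem~4.18]{GL83}.

\begin{theorem}[Gromov--Lawson]\label{th:GL}
For each even $d$ there is $\varepsilon_d>0$ with the following property. Let $Z$ be a complete spin $d$-manifold with $\inf\scal>0$. Let $F$ be a Hermitian bundle with connection over $Z$ which, outside a compact set, is the trivial bundle with the trivial connection. If $|R^F|\leq\varepsilon_d\scal$ everywhere, then
\[
\int_Z\widehat A(Z)\wedge(\ch F-\rk F)=0.
\]
\end{theorem}

\begin{proposition}\label{prop:free}
Let $M$ be a connected spin manifold of dimension $n\geq3$ that has a complete metric with $\scal>0$, and let $a_1,\ldots,a_{n-2}\in H^1(M;\Q)$. Then the homomorphism
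\[
\beta:H^2_c(M;\Z)\to\Q,\qquad \beta(x)=\langle x\cup a_1\cup\cdots\cup a_{n-2},[M]\rangle,
\]
factors through a free abelian group.
\end{proposition}

\begin{proof}
Choose $k\in\{2,3\}$ so that $d=n+k$ is even, and let $\eta=\varepsilon_d/4\pi$. Define a seminorm on $\mathcal H=H^2_c(M;\R)$ by
\[
\|x\|=\inf_\omega\ \sup_M\frac{|\omega|}{\scal},
\]
where $\omega$ runs over the compactly supported closed $2$-forms that represent $x$. We first show that
\begin{equation}\label{small}
\beta(x)=0\quad\text{for every }x\in H^2_c(M;\Z)\text{ with }\|x\|<\eta.
\end{equation}
The argument uses large covers and a product with a large sphere, as in~\cite[\S\S5--6]{GL83}.

Represent $x$ by a form $\omega$ with $|\omega|\leq\eta\scal$. There is a Hermitian line bundle $L$ with connection whose first Chern form is $\omega$, and which is trivial, together with its connection, outside a compact set $K_0$. Thus $|R^L|\leq\frac12\varepsilon_d\scal$. Choose a compact connected domain $K$, and a function $\chi:M\to[0,1]$ which is supported in the interior of $K$ and equals $1$ near $K_0$. After multiplying the $a_i$ by a positive integer, we may assume that their restrictions to $K$ are induced by a smooth map $g:K\to\TT^{n-2}$.

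For a positive integer $q$, let $\widehat M\to M$ be the cover corresponding to the kernel of
\[
(a_1,\ldots,a_{n-2}):\pi_1M\to(\Q/q\Z)^{n-2}.
\]
This cover may be infinite, but a component $\widehat K$ of the preimage of $K$ is a finite cover of $K$. On $\widehat K$ the map $g$ lifts through multiplication by $q$ to a map $\hat g:\widehat K\to\TT^{n-2}$ with $|d\hat g|=|dg|/q$. Let $Z=\widehat M\times S^k_q$, where $S^k_q$ is the round sphere of radius $q$. Then $Z$ is complete and spin, and its scalar curvature is $\scal_M+k(k-1)/q^2$. The product of $\hat g$ with the scaling map of the sphere is a map
\[
f:\widehat K\times S^k_q\to\TT^{n-2}\times S^k,\qquad |df|=O(1/q).
\]

The target of $f$ is a fixed closed manifold of even dimension. By pulling back from a sphere we obtain a bundle $\xi$ over it with $\ch\xi=\rk\xi+\nu$, where $\nu$ is a nonzero class of top degree. Embed $\xi$ in a trivial bundle $\C^r=\xi\oplus\xi^\perp$, and write $d+\theta$ for the sum of the induced connections on the two summands. These choices do not depend on $q$.

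Let $F_0$ be the trivial bundle $\C^r$ over $Z$, with the connection $d+\chi f^*\theta$ on $\widehat K\times S^k_q$ and the trivial connection elsewhere. Near the part of $\widehat K\times S^k_q$ that lies over $K_0$, this bundle is $f^*\xi\oplus f^*\xi^\perp$. Let $F$ be the bundle with connection obtained from $F_0$ by replacing it there with $(L\otimes f^*\xi)\oplus f^*\xi^\perp$, glued in by the trivialization of $L$ outside $K_0$. Both $F_0$ and $F$ are trivial outside $\widehat K\times S^k_q$, and on that set
\[
|R^{F_0}|=O(1/q),\qquad |R^F|\leq\tfrac12\varepsilon_d\scal_M+O(1/q).
\]
Since $\scal_M$ has a positive minimum on $K$, Theorem~\ref{th:GL} applies to both bundles when $q$ is large. Subtracting the two identities gives
\[
0=\int_{\widehat K\times S^k_q}\widehat A(Z)\wedge(e^\omega-1)\wedge(\rk\xi+f^*\nu).
\]
The forms $\widehat A(Z)$ and $\omega$ are pulled back from $\widehat M$, so the term containing $\rk\xi$ contributes nothing. As $\nu$ has degree $d-2$, what remains is $\int\omega\wedge f^*\nu$. This is a nonzero multiple of $\beta(x)$, which proves~\eqref{small}.

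Let $A$ be the image of $H^2_c(M;\Z)$ in $\mathcal H$. It is a countable group, and $\beta$ factors through it. Let $\bar A$ be the closure of $A$ for the seminorm. For $v\in\bar A$ put $\bar\beta(v)=\beta(x)$, where $x\in A$ and $\|v-x\|<\eta/2$. By~\eqref{small} this is a well-defined, locally constant extension of $\beta$. Let $\mathcal V$ be the largest linear subspace of $\mathcal H$ contained in the group $\bar A$. It is closed and connected, so $\bar\beta$ vanishes on it. Hence $\beta$ factors through $A/(A\cap\mathcal V)$.

This quotient lies in $\bar A/\mathcal V$, which is a closed subgroup of the normed space $\mathcal H/\mathcal V$ and contains no line. The intersection of $\bar A/\mathcal V$ with any finite-dimensional subspace is therefore discrete. So every subgroup of finite rank in the countable torsion-free group $A/(A\cap\mathcal V)$ is free. By Pontryagin's criterion~\cite[Theorem~19.1]{Fuchs}, the whole group is free.
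\end{proof}

\section{A bordism theorem for open manifolds}\label{sec:bordism}

In this section manifolds and bordisms may be noncompact and disconnected. A metric is complete if every proper path defined on $[0,\infty)$ has infinite length. A \emph{complex} is a finite-dimensional, locally finite CW complex. For such complexes, cellular approximation and the homotopy extension property hold for proper maps~\cite[Chapter~10]{Geoghegan}. Every bordism has a locally finite handle decomposition, ordered by index, which one obtains from a smooth triangulation.

We begin with the locally finite form of the surgery theorem of Gromov--Lawson~\cite{GL80} and Schoen--Yau~\cite{SY}.

\begin{lemma}\label{lem:surgery}
Suppose that $M$ has a complete metric with $\scal>0$, and that $M'$ is obtained from $M$ by surgery on a locally finite family of disjoint framed spheres of codimension at least $3$. Then $M'$ has a complete metric with $\scal>0$.
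\end{lemma}

\begin{proof}
The construction in~\cite{GL80}, see also~\cite[\S3]{RS01}, takes place in an arbitrarily small neighborhood of each sphere. It first bends $M$, inside $M\times[0,\infty)$, into a hypersurface which ends in a product cylinder over the boundary of a thin tube. It then closes the cylinder with a compact cap. Do this at all the spheres, in a locally finite family of disjoint neighborhoods, and give every cylinder length at least $1$.

If a proper path in $M'$ had finite length, it would have a tail of length less than $1$. This tail cannot meet a cap, since it would then stay in the compact union of that cap and its cylinder. So it lies in the hypersurface. The projection of the hypersurface to $M$ is proper and does not increase lengths, which contradicts the completeness of $M$.
\end{proof}

Let $n\geq4$. Let $N$ be a spin $n$-manifold without boundary which is a subcomplex of a connected, one-ended complex $X$. Let $X_2$ be the union of $N$ and the $2$-skeleton of $X$. We thicken $X_2$ to a spin $(n+1)$-manifold as follows.

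Start with $N\times[0,1]$. For $k=0,1,2$ in turn, attach to the upper boundary one $k$-handle for each $k$-cell of $X$ not in $N$. The $1$-handles are attached compatibly with orientations, and the spin structure is extended over them. By general position, the attaching loops of the $2$-cells can be moved to disjoint embedded circles in the upper boundary. Each circle receives the framing for which the spin structure extends. The adjustments for a given cell take place over a small neighborhood of the smallest subcomplex containing it, so the handles form a locally finite family.

The result is a spin bordism $U_0$ from $N$ to a manifold $M_0$, with a proper homotopy equivalence $U_0\to X_2$ relative to $N$. Seen from $M_0$, the handles have index at least $n-1\geq3$. Thus, up to proper homotopy equivalence,
\begin{equation}\label{connected}
\text{$U_0$ is obtained from $M_0$, and $X$ from $X_2$, by attaching cells of dimension $\geq3$.}
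\end{equation}
In particular $M_0$ is connected and one-ended, and $\pi_1M_0\cong\pi_1X$.

Finally, attach one trivial $2$-handle near each vertex of $X$. This gives a spin bordism $U$ from $N$ to a manifold $M(X,N)$, and the inclusion $N\to X$ still extends to a proper map $U\to X$. The manifold $M(X,N)$ is the connected sum of $M_0$ with copies of $S^2\times S^{n-2}$ along an infinite, locally finite family of balls. Its diffeomorphism type does not depend on this family. Indeed, $M_0$ has one end, so the centers of two such families can be paired by a locally finite family of disjoint arcs, and we can push the balls along the arcs.

The next proof adapts the handle cancellation argument used for compact bordisms in~\cite{GL80}. The summands $S^2\times S^{n-2}$ allow us to use surgery on points and circles only.

\begin{proposition}\label{prop:bordism}
Suppose that $W$ is a spin bordism from $N$ to a manifold $N'$ that has a complete metric with $\scal>0$, and that the inclusion $N\to X$ extends to a proper map $W\to X$. Then $M(X,N)$ has a complete metric with $\scal>0$.
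\end{proposition}

\begin{proof}
The union $U_0\cup_NW$ is a spin bordism from $M_0$ to $N'$ with a proper map to $X$. Choose a locally finite handle decomposition of it relative to $M_0$, ordered by index. Let $V$ be the union of the collar $M_0\times[0,1]$ and the handles of index at most $2$. Seen from $N'$, the other handles have index at most $n-2$. So the upper boundary $\partial_+V$ is obtained from $N'$ by adding disjoint $n$-spheres and performing finitely many rounds of surgery as in Lemma~\ref{lem:surgery}.

By~\eqref{connected}, the map $V\to X$ can be properly deformed into $X_2$, relative to $M_0$. Composing with a proper homotopy inverse of $U_0\to X_2$ and using homotopy extension, we get a proper map $V\to U_0$ which is the identity on $M_0$. By~\eqref{connected} again, this map can be properly deformed into $M_0$, relative to $M_0$. So $V$ has the following properties.
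\begin{enumerate}[label=(\roman*)]
\item $V$ is spin, and it is built from $M_0\times[0,1]$ with a locally finite family of handles of index at most $2$.
\item There is a proper retraction $r:V\to M_0=M_0\times\{0\}$.
\item $\partial_+V$ has a complete metric with $\scal>0$.
\end{enumerate}
By homotopy extension we may always assume that $r$ is the projection on the collar. We now modify $V$ so as to remove its $0$-handles and $1$-handles while keeping (i)--(iii). We shall only attach handles of index $1$ and $2$. These change $\partial_+V$ by surgeries of codimension $n$ and $n-1$, so (iii) is preserved by Lemma~\ref{lem:surgery}.

For each $0$-handle, choose a point $z$ of $\partial_+V$ on its boundary. Move the point $(r(z),1)$ of $M_0\times\{1\}$ off the attaching regions of all handles, to a point $z'$. We can do this along a locally finite family of paths, keeping the points $z'$ distinct. Join $z$ to $z'$ by a new $1$-handle, compatibly with orientations. The spin structure extends, and $r$ extends properly by means of the paths. Each $0$-handle and its new $1$-handle form a ball attached to the collar along a disc. These balls are disjoint and locally finite, so they can be absorbed into the collar. Now there are no $0$-handles.

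For each $1$-handle, choose an arc $\gamma$ in $\partial_+V$ that runs once along it and has its endpoints in $M_0\times\{1\}$. Close up $\gamma$ with the path $r(\gamma)\times\{1\}$. The images of the resulting loops under $r$ are null-homotopic through a locally finite family of homotopies. The attaching regions of the existing handles are tubular neighborhoods of points and circles. By general position we can therefore deform the loops into a locally finite family of disjoint embedded circles which miss the $2$-handles and meet the $1$-handles only in the arcs $\gamma$. Attach a new $2$-handle along each circle, with the framing for which the spin structure extends. Then $r$ extends properly. Each $1$-handle and its new $2$-handle form a cancelling pair. The pairs are disjoint and locally finite, so they too can be absorbed into the collar.

Now $V$ has only $2$-handles. By (ii), their attaching circles bound a locally finite family of singular discs in $M_0$. Put the discs in general position, so that their interiors miss all the circles. If $n\geq5$, they are then embedded and disjoint. If $n=4$, each disc contains finitely many transverse double points. We remove each double point by pushing one sheet along an arc in the other sheet and across the boundary of that sheet, using disjoint arcs. In either case we obtain a locally finite family of disjoint embedded discs.

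It follows that $\partial_+V$ is a locally finite connected sum of $M_0$ with $S^{n-2}$-bundles over $S^2$. These bundles are trivial because $\partial_+V$ is spin. If there are only finitely many of them, we add infinitely many more by Lemma~\ref{lem:surgery}. The resulting manifold is diffeomorphic to $M(X,N)$.
\end{proof}

\section{A non-Borel set of open manifolds}\label{sec:main}

We can now state the main result.

\begin{theorem}\label{th:main}
For every $n\geq4$ there is a continuous map $T\mapsto M_T$ from trees to $\cM_n$ such that the manifolds $M_T$ are one-ended and spin, all have the same fundamental group, and satisfy the following.
\begin{enumerate}[label=(\roman*)]
\item If $T$ is ill-founded, then $M_T$ has a complete metric with $\scal>0$.
\item If $T$ is well-founded, then $M_T$ has no complete metric with $\scal\geq0$.
\end{enumerate}
Consequently, $\cP_n$ and $\cP_n^{\geq}$ are $\Sig$-complete.
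\end{theorem}

The construction starts from a $3$-manifold $G$ that does not depend on $T$. Let $P_0$ be a closed disc. Let $P_j$ for $j\geq1$, and $Q_j$ for $j\geq0$, be copies of a closed disc with two holes. Identify each outer and each inner boundary circle with $S^1$, counterclockwise. Form $G$ from the pieces $P_j\times S^1$ and $S^1\times Q_j$, $j\geq0$, by gluing
\begin{itemize}
\item the outer torus of $P_j\times S^1$ to the outer torus of $S^1\times Q_j$, and
\item the two inner tori of $S^1\times Q_j$ to the two inner tori of $P_{j+1}\times S^1$.
\end{itemize}
Every gluing map is the identity of $S^1\times S^1$. These maps reverse the boundary orientations, so $G$ is oriented, and hence spin.

In each $P_j$ with $j\geq1$, choose two arcs from the point $1$ of the outer circle to the points $1$ of the two inner circles, disjoint except at their common initial point. Removing the boundary and these arcs from $P_j$ leaves an open disc $D_j$. Let $D_0$ be the interior of $P_0$.

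Given a tree $T$, we enlarge $G$ in two steps. First, for each $j$, attach $Y_T\times Q_j$ along $B_0\times Q_j=S^1\times Q_j$. Every boundary torus of $P_j\times S^1$ now has a copy of $\rho\times S^1$ attached along $\{1\}\times S^1$. So for each of the chosen arcs $\alpha$, the annulus $\alpha\times S^1$ extends in both directions to a properly embedded copy of $\R\times S^1$. Second, along each such copy attach $\HH\times S^1$, where $\HH$ is a closed half-plane. Call the result $X_T$.

With product cell structures, $X_T$ is a connected complex containing $G$ as a subcomplex. It has one end, because each $Y_T\times Q_j$ has one end, and the half-planes attached at $P_{j+1}$ join $Y_T\times Q_j$ to $Y_T\times Q_{j+1}$ outside any compact set. Collapsing the half-planes and then the telescopes gives a deformation retraction of $X_T$ onto $G$, which is not proper. We define
\begin{equation}\label{MT}
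M_T=M\big(X_T\times\TT^{n-3},\ G\times\TT^{n-3}\big).
\end{equation}

\begin{lemma}\label{lem:illfounded}
If $T$ is ill-founded, then there is a spin bordism $W$ from $G$ to a disjoint union of copies of $\R^2\times S^1$ such that the inclusion $G\to X_T$ extends to a proper map $W\to X_T$.
\end{lemma}

\begin{proof}
To $G\times[0,1]$ attach $(S^1\times[0,\infty))\times Q_j$ along $S^1\times Q_j\subset G\times\{1\}$, for every $j$, and round the corners. Map this bordism properly to $X_T$ by the projection on $G\times[0,1]$ and by $h\times\mathrm{id}$ on the new pieces, where $h$ comes from Lemma~\ref{lem:push}. Its upper boundary is the disjoint union of the manifolds $\widehat P_j\times S^1$, where $\widehat P_j$ is $P_j$ with a cylinder $S^1\times[0,\infty)$ attached to each boundary circle. The surface $\widehat P_0$ is already a plane.

For $j\geq1$, extend the two arcs in $P_j$ along the rays $\{1\}\times[0,\infty)$ to two proper lines in $\widehat P_j$. The product of either line with $S^1$ is mapped identically onto the boundary of a copy of $\HH\times S^1$ in $X_T$. A small proper homotopy makes the two lines smooth and disjoint, and their complement is then a plane. Choose disjoint closed tubular neighborhoods $\R\times[-1,1]$ of the lines. Attach $\HH\times[-1,1]\times S^1$ to the bordism along each $\R\times[-1,1]\times S^1$. By proper homotopy extension, the map to $X_T$ extends properly over these pieces.

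In the upper boundary, $\widehat P_j$ has now been cut along the two lines, and a half-plane has been glued to each of the four resulting boundary lines. This surface is a plane. The bordism $W$ that we have built deformation retracts to $G$, so the spin structure of $G$ extends over it.
\end{proof}

The set $D_j\times S^1$ is open in $X_T$. Let $e_j\in H^2_c(X_T;\Z)$ be the image of the orientation class under
\[
H^2_c(D_j;\Z)\to H^2_c(D_j\times S^1;\Z)\to H^2_c(X_T;\Z).
\]

\begin{lemma}\label{lem:wellfounded}
There is a class $a\in H^1(X_T;\Q)$ with $\langle e_0\cup a,[G]\rangle=\pm1$. If $T$ is well-founded, then every homomorphism $\psi:H^2_c(X_T;\Z)\to\Z$ vanishes on $e_0$.
\end{lemma}

\begin{proof}
On $P_j\times S^1$ take $2^{-j}$ times the pullback of the generator of $H^1(S^1)$. On $S^1\times Q_j$ take the pullback of the class on $Q_j$ that has the value $2^{-j-1}$ on each inner circle, and therefore $2^{-j}$ on the outer circle. These classes agree on the gluing tori. By the Mayer--Vietoris sequence they come from a rational class on $G$, which we extend to a class $a$ on $X_T$ by the retraction. On $G$ the class $e_0$ is Poincar\'e dual to the core circle of $P_0\times S^1$, and $a$ has the value $1$ on that circle. This proves the first statement.

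For each $j$ we define a homomorphism $\delta_j:C_T\to H^2_c(X_T;\Z)$. Let $u\in C_i$. Evaluation at $u$ is a homomorphism $\pi_1B_i\to\Z$, so it determines a based map $B_i\to S^1$ up to based homotopy. Composing with the projection and the retraction, we get a map $Y_T^{\geq i}\times Q_j\to S^1$ which equals $1$ over the ray $\rho$. At positive heights, $Y_T\times Q_j$ is joined to the rest of $X_T$ only along $\rho\times\partial Q_j$. Extension by the constant $1$ therefore gives a continuous map
\[
X_T\setminus\big(Y_T^{\leq i}\times Q_j\big)\to S^1.
\]
This map represents a class of degree one on the complement of a compact set. Let $\delta_j(u)\in H^2_c(X_T;\Z)$ be its coboundary. The class $\delta_j(u)$ is additive in $u$, and it does not change when $u$ is replaced by its image in $C_{i+1}$. So $\delta_j$ is defined on $C_T$.

For $u=x_\emptyset$ we may use the retraction $Y_T\to B_0=S^1$. The corresponding circle-valued map then extends over all of $X_T$ except $(D_j\cup D_{j+1})\times S^1$. The extension is the projection to the first factor on the outer torus of $P_j\times S^1$ and on the two inner tori of $P_{j+1}\times S^1$. It is constant on the other boundary tori of these two pieces and over the arcs. So it has degree $1$ around the boundary of $D_j$ and degree $-2$ around the boundary of $D_{j+1}$. Hence
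\[
\delta_j(x_\emptyset)=\pm(e_j-2e_{j+1}).
\]

If $T$ is well-founded, then $\psi\circ\delta_j=0$ for all $j$ by Lemma~\ref{lem:group}. Therefore $\psi(e_0)=2^j\psi(e_j)$ for all $j$, and so $\psi(e_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Section~\ref{sec:bordism}, the manifold $M_T$ in~\eqref{MT} is connected, one-ended and spin, and its fundamental group is $\pi_1G\times\Z^{n-3}$.

Suppose that $T$ is ill-founded. Multiplying the bordism of Lemma~\ref{lem:illfounded} by $\TT^{n-3}$ gives a spin bordism from $G\times\TT^{n-3}$ to a disjoint union of copies of $\R^2\times\TT^{n-2}$, with a proper map to $X_T\times\TT^{n-3}$. The product of a paraboloid and a flat torus is complete and has $\scal>0$. So Proposition~\ref{prop:bordism} gives~(i).

Suppose that $T$ is well-founded and that $M_T$ has a complete metric with $\scal>0$. The bordism $U$ from $G\times\TT^{n-3}$ to $M_T$ maps properly to $X_T\times\TT^{n-3}$. Let $\phi:M_T\to X_T$ be the resulting proper map. Put $a_1=\phi^*a$, and let $a_2,\ldots,a_{n-2}$ be the pullbacks to $M_T$ of a basis of $H^1(\TT^{n-3};\Z)$. The two boundary components of $U$ are homologous as locally finite cycles. In the notation of Proposition~\ref{prop:free} we therefore have
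\[
\beta(\phi^*e_0)=\pm\langle e_0\cup a,[G]\rangle\neq0.
\]
Since $\beta$ factors through a free abelian group, some homomorphism $H^2_c(M_T;\Z)\to\Z$ is nonzero on $\phi^*e_0$. Its composition with $\phi^*$ contradicts Lemma~\ref{lem:wellfounded}.

Kazdan proved that a complete manifold with $\scal\geq0$ which is not Ricci-flat has a complete metric with $\scal>0$~\cite[Theorem~B]{Kazdan}. So for well-founded $T$, a complete metric on $M_T$ with $\scal\geq0$ would be Ricci-flat. By Milnor's theorem~\cite{Milnor}, every finitely generated subgroup of $\pi_1M_T$ would then have polynomial growth. But $\pi_1G$ maps onto the fundamental group of the graph whose vertices are the pieces of $G$ and whose edges are the gluing tori. This graph has infinitely many double edges, so $\pi_1M_T$ contains a free group of rank two. This proves~(ii).

It remains to choose the codes continuously. Exhaust $X_T\times\TT^{n-3}$ by finite subcomplexes, the $i$th of which uses only the pieces with $j\leq i$, the telescopes up to height $i$, and fixed compact parts of the half-planes. This subcomplex is built from $C_0,\ldots,C_i$. In the construction of Section~\ref{sec:bordism}, treat the cells of each dimension in the order in which they appear. The choice of a handle involves only a finite subcomplex around its cell and finitely many earlier choices. Only countably many such finite sets of data occur, so we can fix once and for all the choice to be made for each. We do the same for the choices of $B_i$ and $\varphi_i$.

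Each handle is attached near its cell. Hence any compact part of $M_T$ is determined by one of the finite subcomplexes and is unaffected by the rest of the construction. In the same way we fix, step by step, an exhaustion by compact connected domains, the $i$th containing the part of $M_T$ over the $i$th subcomplex, together with identifications of the successive layers with cobordisms from our list. Each term of the resulting code depends on whether finitely many sequences belong to $T$. So the map $T\mapsto M_T$ is continuous.

By (i) and (ii), this map reduces the set of ill-founded trees to both $\cP_n$ and $\cP_n^{\geq}$. Together with Theorem~\ref{th:analytic}, this shows that both sets are $\Sig$-complete.
\end{proof}

\begin{remark}
Here is the precise form of the statement about obstructions made in the introduction. Let $Z$ be a Polish space of possible witnesses, and let $R\subset\cM_n\times Z$ be a Borel set such that $(M,z)\in R$ implies $M\notin\cP_n$. The trees $T$ for which $M_T$ has a witness form an analytic set of well-founded trees. Since the set of all well-founded trees is not analytic, some $M_T$ has no witness and yet has no complete metric with $\scal\geq0$.
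\end{remark}

\begin{remark}
The ill-founded trees are dense in the space of trees. By continuity, every compact domain in every $M_T$ embeds in some $M_{T'}$ that has a complete metric with $\scal>0$.
\end{remark}

\begin{remark}
The failure of Borelness does not depend on our parametrization. After fixing finitely many charts on each cobordism in our list, a code determines an atlas in a Borel way. So the two classes are also non-Borel when smooth manifolds are parametrized by atlases, as in~\cite{BS}.
\end{remark}

\end{document}
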